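\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{A\arabic{theo}}
\newtheorem{lemm}{Lemma}
\newtheorem*{prop}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\sumf}{\sideset{}{^\flat}\sum}
\begin{document}
\title{On the fifth moment of $L$-functions in a symplectic family}
\author{Claude}
\date{Autonomous unpublished manuscript}

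\begin{abstract}
The Keating--Snaith conjecture for families of $L$-functions with symplectic symmetry has been verified over $\Q$ up to the fourth moment. We prove it unconditionally for the fifth moment, with all lower order terms and a power saving. The family consists of the Asai $L$-functions of Hilbert cusp forms of level one and large fixed weight, as the real quadratic field varies. We also prove the analogues of the conjectures of Bui and Keating on the hybrid Euler--Hadamard product for the first five moments of this family, for short Euler products. The proof reduces the moments to counting points in a lattice of rank five.
\end{abstract}
\maketitle

\section{Introduction}

The moments of a family of $L$-functions are expected to reveal its symmetry type. For a symplectic family with conductors of size $X$, Conrey and Farmer \cite{CF} and Keating and Snaith \cite{KS} conjectured that the mean value of $L(\frac12)^k$ is asymptotic to
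\begin{equation}\label{KS}
a_kg_k(\log X)^{k(k+1)/2},\qquad g_k=\prod_{j=1}^k\frac{j!}{(2j)!}.
\end{equation}
Here $a_k$ is an Euler product depending on the family, and $g_k$ comes from the characteristic polynomials of random symplectic matrices. The lower order terms were predicted in \cite{CFKRS}.

For quadratic Dirichlet $L$-functions, \eqref{KS} was proved for $k=1,2$ by Jutila \cite{J} and for $k=3$ by Soundararajan \cite{S}. Shen and Stucky \cite{SS}, using a method of X.~Li \cite{Li}, settled $k=4$ with a saving of a power of $\log X$. Over $\mathbb F_q(t)$ the conjecture holds for each $k$ once $q$ is large in terms of $k$ \cite{BDPW,MPPR}. We know of no symplectic family over a number field for which a moment beyond the fourth has been evaluated in the literature. For the orthogonal family of newforms of prime level there are upper bounds for the fifth moment, due to K\i ral and Young \cite{KY} and to Blomer and Khan \cite{BKh}.

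Gonek, Hughes and Keating \cite{GHK} proposed an explanation for the product $a_kg_k$. One writes the $L$-function as a partial Euler product times a partial Hadamard product, and conjectures that the moments split accordingly. Bui and Keating \cite{BK} carried this over to orthogonal and symplectic families. In the symplectic case they proved the splitting for $k=1,2$.

In this paper we prove both \eqref{KS} and the splitting for $k\le5$, in the symplectic family of Asai $L$-functions \cite{A} over varying real quadratic fields. Earlier work on the moments of these $L$-functions fixes the field and lets the weight grow. In that setting Li and Qi \cite{LQ} evaluated the second moment, refining an upper bound of Luo. Our method says nothing about the fifth moment of quadratic Dirichlet $L$-functions.

We borrow three ideas. Lemma \ref{eis} is a lattice version of the Rankin--Selberg integral for $SO(4)\times GL(2)$, in which an Eisenstein series on $SO(5)$ is restricted to $SO(4)$ \cite{GPR}. The interpretation of a restriction norm as a moment appears, for example, in \cite{LY,BC}. The determination of all the main terms from one of them by the functional equations follows Diaconu, Goldfeld and Hoffstein \cite{DGH}.

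\section{Statement of results}

\subsection{The family.}

We write $\sum^\flat$ for a sum over square-free $d\equiv1\pmod4$, $d>1$. Let $K=\Q(\sqrt d)$, with ring of integers $\cO$ and different $\fd=\sqrt d\,\cO$. Fix an even integer $\kappa\ge\kappa_0$, where $\kappa_0$ is a sufficiently large absolute constant. Let $f$ run over an orthogonal basis of the holomorphic cusp forms of weight $(\kappa,\kappa)$ for $SL(\cO\oplus\fd^{-1})$, consisting of eigenforms of the Hecke operators $T_n$ attached to the ideals $n\cO$, $n\in\mathbb N$. The normalized eigenvalues $\lambda_f(n)$ are real and $\ll n^\epsilon$ \cite{Bl}. Let $\omega_f\geq0$ be the harmonic weight, normalized in \eqref{omega} so that $\sum_f\omega_f\to1$ as $d\to\infty$. The Asai $L$-function
\[
L(s,\As f)=\zeta(2s)\sum_{n\ge1}\frac{\lambda_f(n)}{n^s}
\]
has degree $4$ and conductor $d$. Put
\[
\Lambda_f(s)=d^{s/2}\Gamma_\infty(s)L(\tfrac12+s,\As f),\qquad
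\Gamma_\infty(s)=(2\pi)^{-2s}\Gamma(s+\tfrac12)\Gamma(s+\kappa-\tfrac12).
\]
If $\omega_f\ne0$, then $(s^2-\frac14)\Lambda_f(s)$ is entire, even, and rapidly decreasing in vertical strips \cite{A}.

Fix a smooth function $\Phi$ supported in $[1,2]$ with $\int\Phi=1$, let $\tilde\Phi$ be its Mellin transform, and define
\[
\mathcal M_X[B]=\frac{\pi^2}{2X}\sumf_d\Phi\Big(\frac dX\Big)\sum_f\omega_fB(f).
\]

The arithmetic factors are described by independent random matrices $A_p$. For odd $p$, the matrix $A_p$ is Haar distributed in $O(4)$ with probability $p/(p+1)$, and in $O(3)$ with probability $1/(p+1)$. The matrix $A_2$ is Haar distributed in $O(4)$. Put $L_p(s)=\det(1-A_pp^{-s})^{-1}$ and
\[
a_k=\prod_p\Big(1-\frac1p\Big)^{k(k+1)/2}\E\big[L_p(\tfrac12)^k\big]>0.
\]

\subsection{Moments.}

In the following theorems $\delta$ and $B$ are positive absolute constants.

\begin{theo}\label{A1}
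For $1\le k\le5$ there is a polynomial $Q_k$ of degree $k(k+1)/2$, with leading coefficient $a_kg_k$, such that
\[
\mathcal M_X\big[L(\tfrac12,\As f)^k\big]=Q_k(\log X)+O(X^{-\delta}).
\]
In particular,
\[
\mathcal M_X\big[L(\tfrac12,\As f)^5\big]\sim\frac{a_5}{146313216000}(\log X)^{15}.
\]
\end{theo}

This follows from the full prediction of \cite{CFKRS}, which we prove with shifts and twists. By a \emph{twist of size $\ell$} we mean a product $\ft=\lambda_f(\ell_1)\cdots\lambda_f(\ell_r)$ with $\ell_1\cdots\ell_r=\ell$. We also regard $\ft$ as a random variable, defining $\lambda(n)$ by $\prod_pL_p(s)=\zeta(2s)\sum\lambda(n)n^{-s}$. For $\Re\alpha_i>\frac12$ let
\[
\mathcal A_\ft(\alpha)=\E\Big[\ft\prod_{i=1}^k\prod_pL_p(\tfrac12+\alpha_i)\Big]
=A_\ft(\alpha)\prod_{i\le j}\zeta(1+\alpha_i+\alpha_j).
\]
The law of $A_p$ is invariant under $A_p\mapsto-A_p$, and $\E(\tr A_p)^2=\E\tr A_p^2=1$. Hence the Euler product $A_\ft$ converges absolutely for $\Re\alpha_i>-\frac14$, and $A_1(0)=a_k$.

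\begin{theo}\label{A2}
Let $0\le k\le5$ and $|\alpha_i|\le\delta$, and let $\ft$ be a twist of size $\ell$. Then
\begin{multline*}
\mathcal M_X\Big[\ft\prod_{i=1}^k\Lambda_f(\alpha_i)\Big]
=\sum_{\sigma\in\{\pm1\}^k}X^{\sigma\cdot\alpha/2}\,\tilde\Phi\Big(1+\frac{\sigma\cdot\alpha}2\Big)
\mathcal A_\ft(\sigma_1\alpha_1,\dots,\sigma_k\alpha_k)\prod_{i=1}^k\Gamma_\infty(\sigma_i\alpha_i)\\
+O(\ell^BX^{-\delta}).
\end{multline*}
\end{theo}

The sum over $\sigma$ is holomorphic near $\alpha=0$, by \cite[Lemma 2.5.2]{CFKRS}.

\subsection{The hybrid product.}

Write $\log L(s,\As f)=\sum b_f(n)n^{-s}$, and put
\[
P_Y(f)=\exp\Big(\sum_{n\le Y}\frac{b_f(n)}{\sqrt n}\Big),\qquad Z_Y(f)=L(\tfrac12,\As f)P_Y(f)^{-1}.
\]
As in the theorems of \cite{BK}, the quotient $Z_Y$ stands for the partial Hadamard product.

\begin{theo}\label{A3}
Let $1\le k\le5$. If $X,Y\to\infty$ with $Y\le(\log X)^\delta$, then
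\begin{align*}
\mathcal M_X[P_Y^k]&\sim2^{-k/2}a_k(e^\gamma\log Y)^{k(k+1)/2},\\
\mathcal M_X[Z_Y^k]&\sim2^{k/2}g_k\Big(\frac{\log X}{e^\gamma\log Y}\Big)^{k(k+1)/2}.
\end{align*}
Consequently $\mathcal M_X[L(\frac12,\As f)^k]\sim\mathcal M_X[P_Y^k]\,\mathcal M_X[Z_Y^k]$.
\end{theo}

The constant $2^{k/2}g_k$ is the one in Conjecture S1 of \cite{BK}, and the last assertion is the analogue of Conjecture S2 there. Our range of $Y$ is shorter than the conjectured range $Y\ll(\log X)^{2-\epsilon}$.

In Section 3 we realize the Hilbert modular surfaces inside one space of lattices. In Section 4 we count lattice points. Section 5 contains the main estimate and the proofs of the theorems.

From now on $\epsilon$ is a sufficiently small absolute constant. The letter $C$ denotes absolute constants which do not depend on $\epsilon$ or $\kappa$, and $\kappa_0$ is large in terms of $\epsilon$. Implied constants may depend on $\kappa$, and $e(z)=e^{2\pi iz}$.

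\section{Hilbert modular forms and lattices}

\subsection{Lattices.}

For the facts in this subsection see \cite[Chapters I and IX]{vdG}. On $\mathbb C^2=\R^4$ put $[v,u]_j=\Im(\overline{v_j}u_j)$ and $[v,u]=[v,u]_1+[v,u]_2$. Let $G\cong Sp_4(\R)$ be the group of this form. Let $\cX\cong G/\Gamma$, with $\Gamma=Sp_4(\Z)$, be the space of self-dual lattices $L$.

Let $\cV$ be the five-dimensional space of self-adjoint endomorphisms $S$ of trace zero. Each satisfies $S^2=\Delta(S)$ for a scalar $\Delta(S)$. To $L$ we attach the lattice
\[
\Lambda(L)=\{S\in\cV:\ \tfrac12(t+S)L\subset L\text{ for some }t\in\Z\}.
\]
A symplectic basis of $L$ identifies $\Lambda(L)$ with $\Z^5$, and $\Delta$ with
\[
b^2-4a_1c_1-4a_2c_2 .
\]
By Humbert's lemma, every vector is $\Gamma$-equivalent to one with $a_2=c_2=0$. We write $g(S)$ for the largest $g$ with $S\in g\Lambda(L)$.

The group $G$ is transitive on $\{\Delta=1\}$, and the stabilizer of $J(v_1,v_2)=(v_1,-v_2)$ is $H=SL_2(\R)^2$. For every positive $d\equiv1\pmod4$, square-free or not, let
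\[
\cY_d=\{L\in\cX:\ \sqrt d\,J\in\Lambda(L)\}.
\]
This is a finite union of quotients of $H$ by congruence subgroups of $SL_2$ over $\Q[x]/(x^2-d)$. A fixed Haar measure on $H$ gives it volume $\ll d^2$ and an inner product $\langle\ ,\ \rangle_d$. Fix a bump function $\rho$ of mass one near $J$ on $\{\Delta=1\}$, and a smooth section $g_S\in G$ with $g_SJg_S^{-1}=S$ on its support. Extend both to be homogeneous of degree zero. Integrating over pairs $(L,S)$ in two ways gives
\begin{equation}\label{unfold}
\int_{\cY_d}F=\int_\cX\sum_{\substack{S\in\Lambda(L)\\ \Delta(S)=d}}\rho(S)F(g_S^{-1}L)\,dL .
\end{equation}

Write $L'\sim_nL$ if $L,L'\in\cX$ and $\sqrt n\,L'\subset L$. This relation is symmetric. The Hecke operators on $\cY_d$ are
\[
T_nF(L)=\frac1n\sum_{L'\sim_nL,\ L'\in\cY_d}F(L').
\]
They are self-adjoint, and $T_{mn}=T_mT_n$ for $(m,n)=1$. On holomorphic cusp forms of weight $(\kappa,\kappa)$, the Ramanujan conjecture gives
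\begin{equation}\label{ram}
\|T_n\|\ll n^\epsilon\qquad\text{for }(n,d)=1 .
\end{equation}
Here one applies the theorem of Blasius \cite{Bl}, or of Deligne if $d$ is a square, to $T_n^2$, which is a Hecke operator for $SL_2$ on each component.

For square-free $d$, the space $\cY_d$ is the quotient of $H$ by $SL(\cO\oplus\fd^{-1})$, and the $T_n$ are the commuting operators of Section 2. Each $L\in\cY_d$ is then an $\cO$-module, with $\sqrt d$ acting as $\sqrt d\,J$. On $\Q L$ there is a $K$-bilinear form $\beta$ whose two real embeddings are $[\ ,\ ]_1$ and $[\ ,\ ]_2$.

\subsection{Poincar\'e series.}

In this subsection $d$ is square-free. Put
\[
\tau(v,u)=\frac{u_1/v_1}{[v,u]_1}+\frac{u_2/v_2}{[v,u]_2},\qquad\text{so that}\quad\Im\tau(v,u)=|v_1|^{-2}+|v_2|^{-2}.
\]
If $L\cap Kv=\fa^{-1}v$, then $L=\fa^{-1}v\oplus\fa\fd^{-1}u$ for some $u$ with $\beta(v,u)=1$. The number $\tau_L(v)=\tau(v,u)$ is well defined modulo $\tr(\fa^{-2}\fd)$. For $h\in\mathbb N$ and an integral ideal $\fa$ such that $\fn=h\fa^{-2}$ is integral, define the cusp form
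\[
P_{h,\fa}(L)=(\Nm\fn)^{-1/2}\sum_{v:\ L\cap Kv=\fa^{-1}v}\Big(\frac h{dv_1v_2}\Big)^\kappa e\Big(\frac{h\tau_L(v)}d\Big).
\]
Then $P_{r^2h,r\fa}=P_{h,\fa}$ for $r\in\mathbb N$. We write $P_h=P_{h,\cO}$.

\begin{lemm}\label{hecke}
We have $T_nP_{h,\fa}=\sum_{\fc\mid n,\ \fc\mid\fn}P_{nh,\fa\fc}$. In particular $T_nP_1=P_n$.
\end{lemm}

\begin{proof}
We must sum over $\cO$-lattices $M=\sqrt n\,L'\subset L$ and vectors $v$ with $M\cap Kv=\fa^{-1}v$. Given $v$, write $L=(\fa\fc)^{-1}v\oplus\fa\fc\fd^{-1}u$. Such $M$ exist only if $\fc$ is integral and divides $n$. They are then
\[
M=\fa^{-1}v\oplus n\fa\fd^{-1}(u+xv),\qquad x\in(n\fa^2\fc)^{-1}\fd\big/(n\fa^2)^{-1}\fd ,
\]
and $\tau_M(v)=\tau_L(v)+\tr x$. The sum of $e(nh\tr x/d)$ is $\Nm\fc$ if $\fc\mid\fn$, and $0$ otherwise. Finally $n^{-1}(\Nm\fn)^{-1/2}\Nm\fc=\Nm(n\fn\fc^{-2})^{-1/2}$.
\end{proof}

The next lemma is the form of Petersson's formula that we need.

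\begin{lemm}\label{pet}
There are constants $c_\kappa>0$ and $c_\kappa'$ such that, for $\Nm\fa<d$ and $hh'\le d^{3/2}$,
\[
\langle P_{h,\fa},P_{h'}\rangle_d=\frac{c_\kappa}{\sqrt d}\,\mathbf 1
+c'_\kappa\frac{\Nm\fa}{hh'}\sum_{c\ge1}K_c(h,h')\,I\Big(c\sqrt{\frac d{hh'}}\Big)^2+O(d^{-100}).
\]
Here $\mathbf 1$ is $1$ if $(h,\fa)=(r^2h',r\cO)$ for some $r\in\mathbb N$, and $0$ otherwise, and $I(t)=t^{-1}J_{\kappa-1}(4\pi/t)$. For given $d$ and $\fa$, the function $K_c$ is $\ll c^C$ and has period $c\Nm\fa$ in each variable.
\end{lemm}

\begin{proof}
The inner product is an integral over triples $(L,v,v')$. Suppose first that $v=rv'$ with $r\in K$, so that $\fa=r\cO$. The integral over the unipotent stabilizer of $v$ vanishes unless $h=r^2h'$. Since $\Nm\fa<d$, this forces $r\in\Z$. Rescale $v$ by $\sqrt{d/h}$. The lattice of translations becomes $\fn\fd^{-1}$, which has covolume $\Nm\fn/\sqrt d$, and we obtain the first term.

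In the other terms $\beta(v,v')=c/\sqrt d$ with $0\ne c\in\cO$. The group $H$ acts simply transitively on the pairs $(v,v')$ with a given $c$. For each pair there are $\ll|\Nm c|^C$ lattices $L$, because $cL\subset\cO v+\cO v'\subset L$. We have $\tau_L(v)=\tau(v,v')+\tr x$ with $x\in(c\Nm\fa)^{-1}\fd$, and similarly for $v'$. If $c\in\Z$, then $\tr x/d\in(c\Nm\fa)^{-1}\Z$, which gives the periodicity. After rescaling $v$ and $v'$, the integral over $H$ is a product of two classical Petersson integrals. It is a constant multiple of $I(t_1)I(t_2)$, where $t_j=|c_j|\sqrt{d/hh'}$ and $c_1,c_2$ are the conjugates of $c$.

If $c\notin\Z$, then $R=\max|c_j|\ge\sqrt d/2$, and so $\max t_j\gg R^{1/2}$. There are $\ll R^2$ such $c$ in a dyadic range of $R$. Since $I(t)\ll t^{-1}(1+t)^{1-\kappa}$ and $t_1t_2\ge d^{-1/2}$, their contribution is negligible.
\end{proof}

We now define
\begin{equation}\label{omega}
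\omega_f=\frac{\sqrt d}{c_\kappa}\,\frac{|\langle P_1,f\rangle_d|^2}{\langle f,f\rangle_d}.
\end{equation}
By unfolding, $\langle f,P_n\rangle_d$ is proportional to $a_f(n)n^{1-\kappa}$, where $f=\sum_{\nu\in\cO}a_f(\nu)e(\tr(\nu z)/d)$. Thus $a_f(n)=a_f(1)\lambda_f(n)n^{\kappa-1}$. Asai's functional equation comes from integrating $y^\kappa f(\sqrt d\,z,-\sqrt d\,\bar z)$ against the Eisenstein series for $SL_2(\Z)$, so it needs no assumption on the class number.

Lemmas \ref{hecke} and \ref{pet} show that, for every fixed twist,
\begin{equation}\label{ST}
\lim_{X\to\infty}\mathcal M_X[\ft]=\E[\ft].
\end{equation}
To see this, take independent Haar distributed $u_{\mathfrak p}\in SU(2)$ for the primes of $K$, and independent signs $\eta_p$ for $p\mid d$. Attach to $(h,\fa)$ the random variable
\[
\prod_{\mathfrak p}\tr\mathrm{Sym}^{\mathrm{ord}_{\mathfrak p}\fn}(u_{\mathfrak p})\prod_{p\mid d}\eta_p^{\mathrm{ord}_ph}.
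\]
By the Clebsch--Gordan rule these variables multiply as in Lemma \ref{hecke}. Their expectations are the symbols $\mathbf 1$ of Lemma \ref{pet} with $h'=1$. The resulting $A_p$ is $u_{\mathfrak p}\otimes u_{\bar{\mathfrak p}}$, $u_p\oplus1\oplus(-1)$ or $\eta_p\mathrm{Sym}^2u_{\mathfrak p}$, according as $p$ is split, inert or ramified. These have the eigenvalue laws of the two components of $O(4)$ and of $O(3)$. Averaging over $d$ gives \eqref{ST}.

\subsection{Two $L$-functions from one function on $\cX$.}

A \emph{flag} is a pair $(v,u)$ with $v\ne0$ and $0\ne u\in v^\perp/\R v$. It is \emph{primitive in $L$} if $v$ is primitive in $L$ and $u$ is primitive in $(L\cap v^\perp)/\Z v$. The flags form the space $G/U$, with $U$ maximal unipotent. Both $\tau(v,u)$ and $m(v,u)=[v,u]_1=-[v,u]_2$ depend only on the flag.

Fix $L_0\in\cX$ with a symplectic basis, and in this basis put
\[
a(x)=\mathrm{diag}\big(\sqrt{x_1x_2},\ \sqrt{x_1/x_2},\ \sqrt{x_2/x_1},\ 1/\sqrt{x_1x_2}\big).
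\]
Suppose that $X^{-1}\le x_1\le x_2\le X^\epsilon$. We say that $L$ has \emph{shape $x$} if $L=ga(x)L_0$ with $\|g\|\ll X^{C\epsilon}$. Then $S\in\Lambda(L)$ has length
\begin{equation}\label{shape}
X^{O(\epsilon)}\max\big(|a_1|/x_1,\ |a_2|/x_2,\ |b|,\ |c_2|x_2,\ |c_1|x_1\big).
\end{equation}
Such an $L$ has a primitive flag in a set of measure $\ll X^{C\epsilon}x_1^3x_2$. By unfolding, the lattices of shape $x$ have measure $\ll X^{C\epsilon}x_1^3x_2$. Conjugation by $a(x)$ enlarges upper triangular matrices by at most $X^{C\epsilon}$. So, by Hermite reduction, the relation $\sim_\ell$ with $\ell\le X^\epsilon$ preserves shape.

We write $D_i=-y_i\,\partial/\partial y_i$, and $\Omega$ for the Casimir operator of $G$.

\begin{lemm}\label{eis}
Let $W(y_1,y_2)$ be smooth and supported on $y_i\asymp x_i$, with $D_1^iD_2^jW\ll_{i,j}1$. Suppose that its Mellin transform $\tilde W$ vanishes on $s_1=s_2$ and on $s_1=-s_2$. Then there are functions $E_W$ and $E_W^0$ on $\cX$, linear in $W$, with the following properties.

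\emph{(i)} The restriction of $E_W$ to each $\cY_d$ is a holomorphic cusp form of weight $(\kappa,\kappa)$. For square-free $d$ it equals
\[
d\sum_{n_1,n_2}\frac1{\sqrt{n_1n_2}}W\Big(\frac{n_1}{\sqrt d},\frac{n_2}{\sqrt d}\Big)T_{n_1}T_{n_2}P_1 .
\]

\emph{(ii)} We have $E_W=E_W^0+O(X^{-100})$. The function $E_W^0$ is supported on lattices of shape $x$, and its derivatives of order $j\ge0$ are $\ll_jX^{C\epsilon(j+1)}x_1^{-3/2}x_2^{-1/2}$.

\emph{(iii)} With $\Omega$ suitably normalized, $E^0_{(D_1^2+D_2^2)W}=(\Omega+\frac52)E^0_W+O(X^{-100})$.
\end{lemm}

\begin{proof}
On flags with $m>0$ put
\[
\phi_W(v,u)=\frac1{m(v_1v_2)^\kappa}\int_0^\infty W\Big(m,\frac tm\Big)t^{\kappa-3/2}e(t\tau)\,dt,
\]
and put $\phi_W=0$ elsewhere. Let
\[
W^{(1)}(y)=\sum_{r\ge1}\frac{W(ry_1,ry_2)}r,\qquad W^{(2)}(y)=\sum_{c\ge1}\frac{W^{(1)}(cy_1,y_2/c)}c .
\]
The Mellin transform of $W^{(2)}$ is $\zeta(1+s_1+s_2)\zeta(1+s_1-s_2)\tilde W$, which is entire by hypothesis. Hence $W^{(2)}$ and its derivatives decay faster than any power as either ratio $y_i/x_i$ tends to $0$ or $\infty$. The same holds for $W^{(1)}$. We define $E_W(L)$ to be the sum of $\phi_{W^{(2)}}$ over the primitive flags of $L$.

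We first prove (ii). Directly from the definition,
\begin{equation}\label{scale}
\phi_W\big(\sqrt{x_1x_2}\,v,\ \sqrt{x_1/x_2}\,u\big)=x_1^{-3/2}x_2^{-1/2}\phi_{W(x_1\cdot,\,x_2\cdot)}(v,u).
\end{equation}
Measure the size of the flag on the left by
\[
R=\sum_j(|v_j|^2+|v_j|^{-2})+m+m^{-1}+|\tau|,
\]
evaluated at $(v,u)$. Integration by parts in $t$ shows that the derivatives of $\phi_{W^{(2)}}$ of order $j$ are $\ll_j x_1^{-3/2}x_2^{-1/2}R^{Cj-\kappa/2}$.

If $L$ has a primitive flag of size at most $R$, then $L=ga(x)nL_0$ with $\|g\|\ll R^C$ and $n\in U$ bounded. Hence $L=g'a(x)L_0$ with $\|g'\|\ll(RX^\epsilon)^C$. The eigenvalues of $a(x)$ are $\gg X^{-C\epsilon}\sqrt{x_1x_2}$, and those of $\wedge^2a(x)$ are $\gg X^{-C\epsilon}x_1$. So for any flag of $L$ of size at most $R$, the integer coordinates of its first vector and of its exterior product are $\ll(RX^\epsilon)^C$. There are therefore $\ll(RX^\epsilon)^C$ such flags. We obtain $E_W^0$ by cutting off smoothly at $R\asymp X^\epsilon$, and (ii) follows because $\kappa$ is large.

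By \eqref{scale}, the map $W\mapsto\phi_{W^{(2)}}$ intertwines dilations with the unitarily normalized right action of the torus on $G/U$. The Harish-Chandra isomorphism sends $\Omega$ to $D_1^2+D_2^2-\frac52$. The derivatives of the cut-off contribute a negligible amount, and (iii) follows.

For (i), each term of $E_W$ is holomorphic of weight $(\kappa,\kappa)$ along $H$-orbits, because $m$ is $H$-invariant. The sum is bounded, so it is a cusp form. Now let $d$ be square-free and $L\in\cY_d$. Then $E_W(L)$ is the sum of $\phi_{W^{(1)}}(v,u)$ over primitive $v$ and \emph{all} $u\in(L\cap v^\perp)/\Z v$.

For primitive $v$ we have $L\cap Kv=\fb^{-1}v$, where $\fb$ is an integral ideal with no rational integer factor. Let $b=\Nm\fb$ and $\theta=(d+\sqrt d)/2$. Choose a basis $u',u''$ of $(L\cap v^\perp)/\Z v$ with $\theta v\equiv bu'$ and $[u',u'']=1$. Since $[\theta v,u]=\sqrt d\,m(v,u)$, the vector $u=lu'+cu''$ has
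\[
m=\frac{bc}{\sqrt d},\qquad\tau(v,u)=\tau(v,u'')+\frac{ld}{b^2c}.
\]
Also $\tau(v,u'')-\tau_L(v)\in b^{-1}\tr(\sqrt d\,\fb^{-1})\subset(d/b^2)\Z$. Apply Poisson summation in $l$, with dual variable $j$, and put $n_1=bc$ and $n_2=bj$. This gives
\[
E_W=d\sum_{n_1,n_2}\frac1{\sqrt{n_1n_2}}W^{(1)}\Big(\frac{n_1}{\sqrt d},\frac{n_2}{\sqrt d}\Big)\sum_{\fb:\ b\mid(n_1,n_2)}P_{n_1n_2,\fb}.
\]
Every ideal dividing $(n_1,n_2)$ is uniquely of the form $r\fb$ with $rb\mid(n_1,n_2)$. Inserting the definition of $W^{(1)}$ and using Lemma \ref{hecke}, we obtain (i).
\end{proof}

\section{Lattice points}

Let $\Lambda=\Lambda(L)=\Z^5$. The dual lattice $\Lambda^*=\Z^5$ carries the $\Gamma$-invariant form $\Delta^*(y)=y_0^2-y_1y_1'-y_2y_2'$. We write $|y|$ for the maximum of the coordinates. The \emph{exponent} of a sublattice $\Lambda_0$ means that of $\Lambda/\Lambda_0$.

If $y\in\Lambda^*$ is primitive modulo $q$, then
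\begin{equation}\label{orbit}
\#(\Gamma y\bmod q)\gg q^{4-\epsilon}.
\end{equation}
Indeed, $\Gamma$ surjects onto $Sp_4(\Z/q\Z)$, so it is enough to find $\gg q^4$ points when $q=p^j$. Using Weyl elements and unipotent elements we can arrange that $p\nmid y_1$, or that $p=2$ and $4\nmid y_1$. The torus multiplies $y_1$ by an arbitrary unit, and the Siegel unipotent radical adds to $(y_2,y_0,y_2')$ an arbitrary vector divisible by $y_1$. This gives enough points.

\begin{lemm}\label{dual}
Let $\Lambda_0\subset\Lambda$ have exponent $q_0$, and let $N>1$. The average over $\gamma\in\Gamma$ of the number of $\xi\in(\gamma\Lambda_0)^*$ with $0<|\xi|\le1/N$ is
\[
\ll[\Lambda:\Lambda_0]\,q_0^{C\epsilon}\Big(\frac1{N^5}+\frac1{q_0N^3}\Big).
\]
\end{lemm}

\begin{proof}
Write $\xi=y/q$, where $q\mid q_0$, the vector $y$ is primitive modulo $q$, and $0<|y|\le M=q/N$. On the unit multiples of $y$, the form $\Delta^*$ takes $\gg q^{1-\epsilon}/(q,\Delta^*(y))$ values modulo $q$. By \eqref{orbit}, the orbit of $y$ under $\Gamma\times(\Z/q\Z)^\times$ has $\gg q^{5-2\epsilon}/(q,\Delta^*(y))$ elements. The $q$-torsion of $\Lambda_0^*/\Lambda^*$ has at most $[\Lambda:\Lambda_0]q/q_0$ elements. So the proportion of $\gamma$ with $\xi\in(\gamma\Lambda_0)^*$ is
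\[
\ll[\Lambda:\Lambda_0]\,\frac q{q_0}\,\frac{(q,\Delta^*(y))}{q^{5-2\epsilon}}.
\]
By the divisor bound, $\Delta^*$ takes each value $\ll M^{3+\epsilon}$ times on $|y|\le M$. Separating the value $0$, we get
\[
\sum_{|y|\le M}(q,\Delta^*(y))\ll q^{C\epsilon}(M^5+qM^3).
\]
The lemma follows on summing over $q\mid q_0$.
\end{proof}

For $L'\sim_nL$ let $q(L')$ be the exponent of $\Lambda\cap\Lambda(L')$. If $\sqrt n\,L'$ has elementary divisors $r\mid s\mid n/s\mid n/r$ in $L$, then $q(L')=n/rs$. By the formula for the degree of a double coset, there are $\ll n^\epsilon(n/rs)^3(s/r)$ such $L'$. Hence
\begin{equation}\label{deg}
q(L')\mid n,\qquad\sum_{L'\sim_nL}1\ll n^{3+C\epsilon},\qquad\sum_{L'\sim_nL}\frac1{q(L')}\ll n^{2+C\epsilon}.
\end{equation}

\begin{lemm}\label{stable}
For $0\ne S\in\Lambda$, the number of $L'\sim_nL$ with $S\in\Lambda(L')$ is $\ll g(S)n^{2+C\epsilon}$.
\end{lemm}

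\begin{proof}
We may suppose that $S$ has $a_2=c_2=0$. Given $L'$, let $q=q(L')$. There is a $y\in\Lambda^*$, primitive modulo $q$, which vanishes modulo $q$ on $\Lambda\cap\Lambda(L')$. The number of $z\bmod q$ with $z(S)\equiv0$ and $\Delta^*(z)\equiv\Delta^*(y)$ is $\ll g(S)q^{3+\epsilon}$. This is because there are at most $g(S)q^2$ choices for $(z_1,z_0,z_1')$, and then $z_2z_2'$ is determined. By \eqref{orbit}, the proportion of $\gamma$ with $S\in\Lambda(\gamma L')$ is $\ll g(S)q^{-1+2\epsilon}$. Now sum over $L'$ and use \eqref{deg}.
\end{proof}

\begin{lemm}\label{square}
For odd square-free $r$, the indicator function of $\{S\in\Lambda:r^2\mid\Delta(S)\}$ is a sum, with signs, of indicator functions of lattices $\Lambda_r$. These form a $\Gamma$-invariant family of $\ll r^{3+\epsilon}$ lattices. Their exponents $q(\Lambda_r)$ divide $r^2$, and $\sum q(\Lambda_r)^{-1}\ll r^{1+\epsilon}$.
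\end{lemm}

\begin{proof}
By multiplicativity we may take $r=p$. For each of the $O(p^3)$ isotropic lines $l$ modulo $p$, choose a generator $S_l$ with $p^2\mid\Delta(S_l)$. Let $\Lambda^l$ consist of the $S$ which lie in $l$ modulo $p$ and are orthogonal to $S_l$ modulo $p^2$. The indicator function is
\[
1_{p\Lambda}+\sum_l(1_{\Lambda^l}-1_{\Lambda^l\cap p\Lambda}),
\]
and the lattices in the sum over $l$ have exponent $p^2$.
\end{proof}

\begin{lemm}\label{single}
Let $E_W$ be as in Lemma \ref{eis}, with $x_1=N/\sqrt X$ and $N\ge1$. Let $d\asymp X$, and let $g$ denote the function $L\mapsto g(\sqrt d\,J)$ on $\cY_d$. Then
\[
\int_{\cY_d}g|E_W|^2\ll X^{C\epsilon}\big(X^{3/2}+1_{d=\square}X^2N^{-2}\big).
\]
The same bound holds for $T_{\ell_1}\cdots T_{\ell_r}E_W$ if $\ell_1\cdots\ell_r\le X^\epsilon$.
\end{lemm}

\begin{proof}
Up to a negligible error, either function is bounded by $X^{C\epsilon}x_1^{-3/2}x_2^{-1/2}$ and supported on lattices of shape $x$. By \eqref{unfold}, it suffices to prove the bound for the sum of $g(S)$ over $S\in\Lambda(L)$ of length $\ll\sqrt X$ with $\Delta(S)=d$, where $L$ has shape $x$.

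We use \eqref{shape} and omit factors $X^{C\epsilon}$. Fix $g$ with $g^2\mid d$, and count $S\in g\Lambda(L)$. There are $\ll X^{3/2}/g$ choices for $(a_2,b,c_2)$. If $b^2-4a_2c_2\ne d$, the divisor bound then determines $a_1$ and $c_1$. Otherwise $a_1c_1=0$, which allows $\ll X/gN$ pairs $(a_1,c_1)$. In that case $b^2-4a_2c_2=d$ has $\ll\sqrt X+1_{d=\square}X/N$ solutions.
\end{proof}

\section{The symplectic family}

\subsection{The main estimate.}

We never compute an off-diagonal main term. Instead we show that a fixed differential operator removes all the main terms. Let
\[
P(s,w)=\prod_{\sigma\in\{\pm1\}^k}\Big(w-1-\frac{\sigma\cdot s}2\Big)\prod_{i<j}(s_i^2-s_j^2)\prod_{i,j,i',j'\text{ distinct}}(s_i^2+s_j^2-s_{i'}^2-s_{j'}^2).
\]
This polynomial is even in each $s_i$, and symmetric in the $s_i$ up to sign. For a function $F(y_1,\dots,y_k,y_0)$, let $P(D)F=P(D_1,\dots,D_k,D_0)F$, and put
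\[
\mathcal S(F)=\sumf_d\sum_f\omega_f\,\ft\sum_{n_1,\dots,n_k}\frac{\lambda_f(n_1)\cdots\lambda_f(n_k)}{\sqrt{n_1\cdots n_k}}
F\Big(\frac{n_1}{\sqrt d},\dots,\frac{n_k}{\sqrt d},\frac dX\Big).
\]

\begin{prop}
Let $k\le5$, $\ell\le X^\epsilon$ and $\frac14\le N_i\le X^{1/2+\epsilon}$. Let
\[
F=w_0(y_0)\prod_{i=1}^kw_i(y_i\sqrt X/N_i),
\]
where $w_0$ is smooth and supported in $[1,2]$, and the other $w_i$ are smooth and supported in $[\frac12,2]$. Then
\[
\mathcal S(P(D)F)\ll X^{1-1/2000}\prod_{i=0}^k\|w_i\|_{C^A},
\]
where $A$ depends only on $\kappa$.
\end{prop}

Only boundedly many derivatives are used below, so we may suppose that the norms are at most $1$. For $k<i\le5$ put $n_i=1$ and $N_i=\frac14$. Order the variables so that $N_1\ge\dots\ge N_5$, and let $\eta=1/100$. There are three cases.

\subsubsection{The case $N_4\ge X^\eta$.}

We can write $P(D)F$ as a sum of $O(1)$ functions
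\begin{equation}\label{cas}
(D_1^2+D_2^2-D_3^2-D_4^2)\,W(y_2,y_1)\overline{W'}(y_4,y_3)V(y_5,y_0).
\end{equation}
Here $W$ and $W'$ satisfy the hypotheses of Lemma \ref{eis}, because $P$ is divisible by $(s_1^2-s_2^2)(s_3^2-s_4^2)$. Let $T_\ft=T_{\ell_1}\cdots T_{\ell_r}$. By \eqref{omega}, Lemma \ref{eis}(i) and Parseval's identity,
\[
\mathcal S(W\overline{W'}V)=\sum_{d\equiv1\,(4)}\mu^2(d)\,\mathcal I(d),
\]
where
\begin{equation}\label{Id}
\mathcal I(d)=\frac1{c_\kappa d^{3/2}}\sum_{n\ll N_5}\frac1{\sqrt n}V\Big(\frac n{\sqrt d},\frac dX\Big)\langle T_nE_W,T_\ft E_{W'}\rangle_d .
\end{equation}
This expression is defined whether or not $d$ is square-free. We write $\mu^2(d)=\sum_{r^2\mid d}\mu(r)$ and split the sum at
\[
R=N_4^{3/5}.
\]

\emph{The terms $r>R$.} Write $n=n'n''$, with $n'\mid d^\infty$ and $(n'',d)=1$. By Cauchy's inequality and Lemma \ref{stable},
\[
|\langle T_{n'}F_1,F_2\rangle_d|\ll(n')^{1+C\epsilon}\,\|\sqrt g\,F_1\|_d\,\|\sqrt g\,F_2\|_d .
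\]
The operator $T_{n''}$ commutes with multiplication by the locally constant function $g$, and it satisfies \eqref{ram}. For each of the $\ll X^\epsilon$ values of $n'$, the sum of $n'/\sqrt{n'n''}$ over $n''$ is $\ll\sqrt{N_5}$. Hence Lemma \ref{single} gives
\[
\mathcal I(d)\ll X^{C\epsilon}\sqrt{N_5}\,\big(1+1_{d=\square}X^{1/2}N_4^{-2}\big).
\]
Only $\ll X/R$ values of $d$ occur, each with $\ll X^\epsilon$ values of $r$. The contribution of these terms is
\[
\ll X^{1+C\epsilon}\sqrt{N_5}/R\ll X^{1+C\epsilon}N_4^{-1/10}.
\]

\emph{The terms $r\le R$.} Replace $E_W$ and $E_{W'}$ by $E^0_W$ and $E^0_{W'}$, open the Hecke operators, and apply \eqref{unfold}. The sum over $d$ becomes a sum over $S$, and we obtain
\begin{equation}\label{geo}
\sum_{n\ll N_5}\frac1{\ell n^{3/2}}\int_\cX\sum_{L'\sim_nL}\ \sum_{\mathbf L}\ \sum_{\substack{r\le R\\ r\text{ odd}}}\mu(r)\sum_S\chi(S)h(S)\,dL .
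\end{equation}
Here $\mathbf L$ runs over the $\ll X^{C\epsilon}$ chains of lattices which start at $L$ and define $T_\ft$; let $L''$ be the last member. The function $\chi$ is the indicator function of the conditions that $S\in\Lambda(L')$, that $S\in\Lambda(M)$ for every member $M$ of $\mathbf L$, and that $\Delta(S)$ is odd and divisible by $r^2$. Finally
\[
h(S)=\frac{\rho(S)}{c_\kappa\Delta(S)^{3/2}}V\Big(\frac n{\sqrt{\Delta(S)}},\frac{\Delta(S)}X\Big)E^0_W(g_S^{-1}L')\,\overline{E^0_{W'}(g_S^{-1}L'')}.
\]
Apply Poisson summation to the sum over $S$.

The zero frequency contributes the density of $\chi$ times $\int_\cV h$. The density is unchanged when $G$ moves all the lattices together, so we can remove $g_S$ by a change of variable in $L$. For each $n$ the result is a constant, independent of $W$ and $W'$, times
\[
\int_\cX(\mathcal C_nE^0_W)\,\overline{E^0_{W'}},
\]
where $\mathcal C_n$ is a finite combination of Hecke correspondences on $\cX$. The operator $\mathcal C_n$ commutes with $G$, hence with $\Omega$, and $\Omega$ is symmetric. By Lemma \ref{eis}(iii), the zero frequencies of the two halves of \eqref{cas} cancel, up to a negligible error.

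We turn to the other frequencies. By Lemma \ref{eis}(ii),
\[
\hat h(\xi)\ll_jX^{1+C\epsilon}\psi(L')\psi'(L)\big(1+\|\xi\|X^{1/2-C\epsilon}\big)^{-j}.
\]
Here $\|\xi\|$ is the Euclidean norm, and $\psi,\psi'$ are multiples of the indicator functions of the two shapes, with $L^2$-norms $\ll X^{C\epsilon}$. We may therefore restrict to $\|\xi\|\le X^{-1/2+C\epsilon}$. Let $\mathcal E(L,L')$ be the sum of $|\hat\chi(\xi)|$ over these $\xi\ne0$ and over $r$, maximized over $\mathbf L$. We claim that
\begin{equation}\label{schur}
\sum_{L'\sim_nL}\mathcal E(L,L')\ll X^{C\epsilon}\sum_{r\le R}\Big(\frac{n^3r^3}{N_4^5}+\frac{n^2r\,(n,r^2)}{N_4^3}\Big)
\end{equation}
if $\psi'(L)\ne0$, and that the same bound holds for the sum over $L$ if $\psi(L')\ne0$.

Both shapes have $x_1\ge N_4/\sqrt X$. By \eqref{shape}, our frequencies have $|\xi|\ll X^{C\epsilon}/N_4$ in the coordinates of whichever lattice is held fixed. Apply Lemma \ref{square} to that lattice. Then $\chi$ becomes a sum of functions bounded by $1$, each supported on a lattice
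\[
\Lambda_0=\Lambda(L)\cap\Lambda(L')\cap\Lambda_r
\]
and periodic modulo $2\ell\Lambda_0$. The Fourier coefficients of such a function are $\ll[\Lambda:\Lambda_0]^{-1}$, and they are supported on $(2\ell\Lambda_0)^*$. As $\Lambda_r$ and the other lattice vary, the $\Lambda_0$ form a $\Gamma$-invariant family. The exponent of $\Lambda_0$ is at least $q\,q(\Lambda_r)/(n,r^2)$, where $q$ is the exponent of $\Lambda(L)\cap\Lambda(L')$. So \eqref{schur} follows from Lemma \ref{dual}, \eqref{deg} and Lemma \ref{square}.

By \eqref{schur} and Cauchy's inequality, the non-zero frequencies contribute to \eqref{geo}
\[
\ll X^{1+C\epsilon}\Big(\frac{N_5^{5/2}R^4}{N_4^5}+\frac{N_5^{3/2}R^2}{N_4^3}\Big)\ll X^{1+C\epsilon}N_4^{-1/10},
\]
since $N_5\le N_4$. This proves the Proposition in the first case.

\subsubsection{The case $N_4<X^\eta$, $N_3>X^{3\eta}$.}

We pair the variables differently, and write $P(D)F$ as a sum of $O(1)$ functions
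\[
W(y_4,y_1)\overline{W'}(y_3,y_2)V(y_5,y_0),
\]
with $W$ and $W'$ as in Lemma \ref{eis}. If $k=3$, the variable $y_4$ must first be introduced. To do so, insert a bump function of $y_4\sqrt X$ which is $1$ on $[0.7,1]$ and supported in $[0.5,1.4]$; this selects $n_4=1$. Then apply the two operators $W\mapsto W-W(2y_4,2^{\pm1}y_1)$. They do not change the sum, and they supply the required zeros of $\tilde W$.

We again arrive at \eqref{Id}. On the support of $E^0_W$ the shortest vector of $\Lambda(L)$ has length $N_4X^{-1/2+O(\epsilon)}$. On the support of $E^0_{W'}$ it has length $N_3X^{-1/2+O(\epsilon)}$. The ratio is at least $X^{2\eta-C\epsilon}$. By \eqref{deg}, the Hecke operators change this length by a factor of at most $n\ell\ll X^{\eta+\epsilon}$. Hence $\langle T_nE^0_W,T_\ft E^0_{W'}\rangle_d=0$, and the sum is negligible.

\subsubsection{The case $N_4<X^\eta$, $N_3\le X^{3\eta}$.}

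Let $m=\ell n_3n_4n_5\ll X^{6\eta}$. By Lemma \ref{hecke},
\[
\sum_f\omega_f\,\ft\prod_i\lambda_f(n_i)=\frac{\sqrt d}{c_\kappa}\sum_{\fa\mid m}b_\fa(n_1)\langle P_{mn_1,\fa},P_{n_2}\rangle_d .
\]
The coefficients $b_\fa(n_1)$ are $\ll X^{C\epsilon}$ and have period $m^2$ in $n_1$. We apply Lemma \ref{pet}.

The diagonal terms have $n_2=mn_1/r^2$ with $r\mid m$. Their coefficients depend on $d$ only through the splitting of the primes dividing $m$, hence only on $d$ modulo $8m$. In each residue class, the sum over square-free $d$ is a constant times
\[
\int_0^\infty(P(D)F)\Big(\frac{n_1}{\sqrt t},\dots,\frac{n_k}{\sqrt t},\frac tX\Big)dt,
\]
with an error $O(X^{1/2})$. The factor $w-1-\frac12\sum s_i$ of $P$ makes the integrand a derivative in $t$, so the integral vanishes. The errors add up to $\ll X^{1/2+12\eta+C\epsilon}$.

In the off-diagonal terms we may cut off smoothly to $c\sqrt{d/mn_1n_2}\ll X^\eta$, since $I(t)\ll t^{-\kappa}$. Nothing remains unless $N_2\gg X^{1/2-9\eta}$. In that case $c\ll X^{5\eta}$, and the argument of $I$ is $\gg X^{-4\eta}$. The arithmetic factors have period $cm^2\ll X^{17\eta}$ in $n_1$ and $n_2$. By Poisson summation, the sum over $n_1,n_2$ is, up to a negligible error, a multiple of
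\[
\iint(P(D)F)\Big(\frac{t_1}{\sqrt d},\frac{t_2}{\sqrt d},\dots\Big)h(t_1t_2)\frac{dt_1}{t_1}\frac{dt_2}{t_2}
\]
for a smooth function $h$. This vanishes because $s_1-s_2$ divides $P$. The proof of the Proposition is complete.

\subsection{Proof of Theorem \ref{A2}.}

Put $\Lambda_f^*(s)=(s^2-\frac14)\Lambda_f(s)$, and for $c>|\Re\alpha|$ let
\[
V_\alpha(y)=\frac1{2\pi i}\int_{(c)}(s^2-\tfrac14)\Gamma_\infty(s)\zeta(1+2s)y^{-s}\frac{2s\,ds}{s^2-\alpha^2}.
\]
Since $\Lambda_f^*$ is even and entire, Cauchy's theorem gives, for every $j\ge0$,
\[
\alpha^{2j}\Lambda_f^*(\alpha)=\sum_n\frac{\lambda_f(n)}{\sqrt n}(D^{2j}V_\alpha)\Big(\frac n{\sqrt d}\Big).
\]
Moreover $D^jV_\alpha(y)\ll y^{-c}$ for every $c>|\Re\alpha|$. Let
\[
M(\alpha;d)=\sum_f\omega_f\,\ft\prod_{i=1}^k\Lambda_f^*(\alpha_i),\qquad Z(\alpha,w)=\sumf_d\frac{M(\alpha;d)}{d^w}.
\]
As $P$ is even in each $s_i$, for any smooth $w_0$ supported in $[1,2]$ we have
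\[
\sumf_dM(\alpha;d)\,\big(P(\alpha,D_0)w_0\big)\Big(\frac dX\Big)=\mathcal S\Big(P(D)\Big[w_0(y_0)\prod_iV_{\alpha_i}(y_i)\Big]\Big).
\]
Split each $V_{\alpha_i}$ by a smooth dyadic partition of unity. The pieces with some $N_i>X^{1/2+\epsilon}$ are negligible, and the Proposition applies to the others. With $\delta_0=1/4000$, the right side is
\[
\ll\ell^BX^{1-\delta_0+\frac12\sum|\Re\alpha_i|}\,\|w_0\|_{C^A},
\]
locally uniformly in $\alpha$. For $\ell>X^\epsilon$ this bound is trivial once $B$ is large.

The Mellin transform in $X$ of the left side is $\tilde w_0(w)P(\alpha,w)Z(\alpha,w)$. Hence $PZ$ continues holomorphically to
\begin{equation}\label{region}
\Re w>1-\delta_0+\tfrac12\sum_i|\Re\alpha_i| .
\end{equation}
Taking $w_0(y)=\Phi(y)y^{1-w}$ shows that $PZ\ll\ell^B(1+|w|)^A$ on vertical lines in this region.

Let $\mathcal R(\alpha)$ be the residue of $Z$ at $w=1+\frac12\sum\alpha_i$. By \eqref{region} it is meromorphic on the convex domain $\sum(|\Re\alpha_i|-\Re\alpha_i)<2\delta_0$. When every $\Re\alpha_i\ge1$, the Dirichlet series converge absolutely and uniformly in $f$. Our $d$ have density $2/\pi^2$, so \eqref{ST} gives
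\[
\mathcal R(\alpha)=\frac2{\pi^2}\mathcal A_\ft(\alpha)\prod_i(\alpha_i^2-\tfrac14)\Gamma_\infty(\alpha_i).
\]
By analytic continuation this holds near $\alpha=0$. Since $Z$ is even in each $\alpha_i$, its residue at $w=1+\frac12\sigma\cdot\alpha$ is $\mathcal R(\sigma_1\alpha_1,\dots,\sigma_k\alpha_k)$.

Now take $|\alpha_j|=3^{j-8}\delta_0$. On this torus the factors of $P$ which do not involve $w$ are non-zero, and the $2^k$ poles are distinct. We write the moment as
\[
\frac1{2\pi i}\int Z(\alpha,w)\tilde\Phi(w)X^w\,dw
\]
and move the contour to $\Re w=1-\delta_0/2$. This proves the theorem on the torus, and the maximum principle extends it to the polydisc inside.

\subsection{Proof of Theorem \ref{A1}.}

Take $\ft=1$ and $\alpha=0$ in Theorem \ref{A2}, and divide by $\Gamma_\infty(0)^k$. By \cite[Lemma 2.5.2]{CFKRS}, the main term is a polynomial in $\log X$. It is also the mean of the main term over the torus $|\alpha_j|=j/\log X$. On this torus each of the $2^k$ summands is $\ll(\log X)^{k(k+1)/2}$. So to leading order we may replace $\zeta(1+s)$ by $1/s$, and $A_1$, $\tilde\Phi$, $\Gamma_\infty$ by their values at $\alpha=0$. The theorem then follows from the random matrix identity \cite{KS,CFKRS}
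\[
\lim_{\alpha\to0}\sum_\sigma X^{\sigma\cdot\alpha/2}\prod_{i\le j}\frac1{\sigma_i\alpha_i+\sigma_j\alpha_j}=g_k(\log X)^{k(k+1)/2}.
\]

\subsection{Proof of Theorem \ref{A3}.}

The coefficient $b_f(p^j)$ is a universal polynomial in $\lambda_f(p),\dots,\lambda_f(p^j)$, whose monomials are twists of size at most $p^j$. So $\log P_Y$ is a combination of twists of size at most $Y$, with coefficients of total size $\ll Y^C$. Also $\log P_Y\ll\sqrt Y$, both for the forms $f$ and in the random model.

Truncate the exponential series for $P_Y^{\pm k}$ after $c\log X/\log Y$ terms, where $c$ is a small constant. If $Y\le(\log X)^{c/5}$, the error is $O(X^{-2})$. This is admissible by the convexity bound $L(\frac12,\As f)\ll d^{1/4+\epsilon}$. We apply Theorem \ref{A2} to each of the remaining twists. If $c$ is small enough, the errors add up to a negative power of $X$. Hence Theorem \ref{A2} holds, with a power saving, for $\ft=P_Y^{\pm k}$.

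In the random model,
\[
\rho_Y:=P_Y^{-1}\prod_{p\le Y}L_p(\tfrac12)=\exp\Big(\sum_{\sqrt Y<p\le Y}\frac{\tr A_p^2}{2p}+o(1)\Big).
\]
The exponent is bounded, has mean $\frac12\log2+o(1)$, and has variance $o(1)$. So $\rho_Y\to\sqrt2$ in probability. This remains true if the law of each $A_p$ is weighted by $L_p(\frac12)^k=1+O(p^{-1/2})$. Using the case of Theorem \ref{A2} with no $L$-functions, and Mertens' theorem, we get
\begin{align*}
\mathcal M_X[P_Y^k]&\sim\E\Big[\rho_Y^{-k}\prod_{p\le Y}L_p(\tfrac12)^k\Big]\\
&\sim2^{-k/2}\prod_{p\le Y}\E\big[L_p(\tfrac12)^k\big]\sim2^{-k/2}a_k(e^\gamma\log Y)^{k(k+1)/2}.
\end{align*}

Next let $\ft=P_Y^{-k}$ and $\alpha_i\ll1/\log X$. Then $\prod_{p\le Y}L_p(\frac12+\alpha_i)/L_p(\frac12)=1+o(1)$ uniformly, and the primes $p>Y$ contribute $1+o(1)$ to $A_\ft(\alpha)$. Hence
\[
A_\ft(\alpha)\sim\E[\rho_Y^k]\prod_{p\le Y}\Big(1-\frac1p\Big)^{k(k+1)/2}\sim2^{k/2}(e^\gamma\log Y)^{-k(k+1)/2}.
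\]
The argument of the previous subsection, with this value in place of $a_k$, gives the formula for $\mathcal M_X[Z_Y^k]$. Together with Theorem \ref{A1}, this completes the proof.

\end{document}
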